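\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qlbar}{\overline{\Q}_\ell}
\newcommand{\Flbar}{\overline{\F}_\ell}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Vbar}{\overline{V}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
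\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Modularity of elliptic curves via ordinary lifting]{Modularity of elliptic curves over imaginary quadratic fields via ordinary lifting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Caraiani and Newton proved that all elliptic curves over an imaginary quadratic field $F$ are modular if $X_0(15)(F)$ is finite. We give a short proof of their theorem. It needs no hypothesis on $X_0(15)$, and it works over every imaginary CM field that does not contain $\zeta_5$.

We use a prime switch introduced by OpenAI, and show that it can be carried out with abelian varieties that have purely toric reduction at the relevant primes. The ordinary theory of Allen--Khare--Thorne is then sufficient. Crystalline local-global compatibility, Barsotti--Tate modularity lifting and the study of quadratic points on modular curves all drop out of the argument.
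\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An elliptic curve $E$ over a number field $F$ is called \emph{modular} when it has complex multiplication, or when $L(E,s)$ is the $L$-function of a cuspidal automorphic representation of $\GL_2(\A_F)$ of parallel weight $2$.

The main theorem of Caraiani--Newton \cite[Theorem 1.1]{CN} says that all elliptic curves over an imaginary quadratic field $F$ are modular, provided that $X_0(15)(F)$ is finite. A recent preprint of OpenAI \cite{OAI} builds on their work to remove the finiteness hypothesis. Our purpose is to give a short proof of the resulting statement that quotes no result from either paper.

\begin{theorem}[Corollary~\ref{cor:IQ}]\label{thm:intro IQ}
All elliptic curves over imaginary quadratic fields are modular.
\end{theorem}

\noindent The degree of the field plays no role in the argument, and we obtain the following.

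\begin{theorem}[Theorem~\ref{thm:CM}]\label{thm:intro CM}
If $F$ is an imaginary CM field and $\zeta_5\notin F$, then all elliptic curves over $F$ are modular.
\end{theorem}

Over $\Q$, modularity is due to Wiles, Taylor--Wiles and Breuil--Conrad--Diamond--Taylor \cite{Wil,TW,BCDT}, and over real quadratic fields to Freitas--Le~Hung--Siksek \cite{FLHS}. (Recent work of Le~Hung over general totally real fields is reported in \cite[Remark 1.1]{MPV}; we have not seen it.) Over imaginary CM fields, potential modularity was proved in \cite{ACC} and \cite{BCGP}. Allen--Khare--Thorne \cite{AKT} then proved modularity for a positive proportion of curves when $\zeta_5\notin F$. Their method uses lifting theorems for \emph{ordinary} Galois representations. It requires the curve to be ordinary above a small prime, and to have sufficiently large Galois image modulo that prime.

The two requirements are dealt with separately in \cite{CN}. The first is removed by a potentially Barsotti--Tate lifting theorem. This rests on a new local-global compatibility theorem for torsion classes, whose proof takes up most of that paper. The second leads to the study of quadratic points on six modular curves, partly by computer.

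The preprint \cite{OAI} replaces the modular curves by a prime switch. For a large prime $p$, it constructs a one-parameter family of cyclic covers $C_t$ of degree $3p$ of quadratic twists $E_t$ of $E$. Each character $\theta$ of $\mu_{3p}$ cuts out a compatible system $V_\theta$ of rank two in $H^1(C_t)$. If $\eta$ and $\psi$ have orders $3$ and $p$, there are congruences
\begin{equation}\label{eq:chain}
H^1(A_t)=V_\eta\ \underset{p}{\equiv}\ V_{\eta\psi}\ \underset{3}{\equiv}\ V_\psi\ \underset{p}{\equiv}\ V_1=H^1(E_t),
\end{equation}
where $A_t$ is an elliptic curve that varies with $t$. Modularity is passed from left to right. The local behaviour of the $V_\theta$ is controlled by comparison with a degenerate fibre whose Jacobian is $E^{3p}$, so it reflects that of $E$. The lifting theorem of \cite{CN} and its application \cite[Theorem 6.1]{CN} remain essential inputs.

The new idea here is to specialize the same family near a different fibre. When $t$ is the $x$-coordinate of a point of order $3p$ on $E$, the curve $C_t$ degenerates to a genus one curve and a line meeting in $3p$ points. If $t$ is $v$-adically close to this value, then the complement of $E_t$ in $\Jac(C_t)$ has potentially toric reduction at $v$. This holds whatever the reduction of $E$, and even when $v$ divides the degree of the cover. After a solvable base change we can impose this condition at all places above $3$, $5$ and $p$, which makes the first three terms of \eqref{eq:chain} ordinary there. The last term only has to be ordinary above $p$, and we are free to choose $p$. Every step is then covered by \cite{AKT}.

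\begin{remark}\leavevmode
\begin{enumerate}
\item Our automorphic inputs are two results of \cite{AKT}, solvable base change, and Varma's local-global compatibility away from the coefficient prime. They are stated in \S\ref{sec:inputs}. The paper \cite{AKT} is deep, and relies on the ordinary theory of \cite{ACC}, but both earlier proofs already depend on it.
\item The family $C_t$, its involution and the chain \eqref{eq:chain} are due to \cite{OAI}. So is the description of the degenerate fibre by a blow-up; a fibre of the same shape is used there to compute monodromy. We prove all the properties that we need. Related dihedral covers appear in \cite{TTV,Ell}, and chains of congruences that remove one prime at a time from the monodromy appear in \cite{Dar}. Obtaining ordinarity by moving close to a cusp is a familiar device, used for modular curves in \cite[\S9]{AKT}.
\end{enumerate}
\end{remark}

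Section~\ref{sec:lifting} puts the automorphic inputs into a convenient form. Section~\ref{sec:covers} constructs the covers and computes their reduction and monodromy. Section~\ref{sec:modularity} proves Theorems~\ref{thm:intro IQ} and~\ref{thm:intro CM}.

\subsection*{Notation}
For a number field $K$, the absolute Galois group is $G_K$ and the Galois closure over $\Q$ is $\widetilde{K}$. Frobenius elements are geometric, and $\epsilon_\ell$ is the $\ell$-adic cyclotomic character. A bar over an $\ell$-adic representation denotes its semisimplified reduction. The cohomology of a variety is always taken over an algebraic closure of the ground field.

For each prime $\ell$ we fix an isomorphism $\iota_\ell:\Qlbar\to\C$. If $K$ is an imaginary CM field and $\pi$ is a regular algebraic cuspidal automorphic representation of $\GL_2(\A_K)$, then $r_\ell(\pi)$ is the semisimple representation of $G_K$ attached to $(\pi,\iota_\ell)$ in \cite{HLTT}. Our normalizations are those of \cite{AKT}, in which parallel weight $2$ is called \emph{weight $0$}. An elliptic curve $E/K$ without CM is modular if and only if $H^1(E,\Qlbar)\cong r_\ell(\pi)$ for some $\ell$ and some $\pi$ of weight $0$, and the local factors then agree at every place \cite[Lemma 9.1]{AKT}.

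\section{Automorphy lifting}\label{sec:lifting}

\subsection{Group theory}
Let $\ell$ be an odd prime. By Dickson's classification, a finite subgroup of $\PGL_2(\Flbar)$ lies in a Borel subgroup, or is dihedral of order prime to $\ell$, or is isomorphic to $A_4$, $S_4$, $A_5$, $\PSL_2(\F_{\ell^r})$ or $\PGL_2(\F_{\ell^r})$. We use two consequences.
\begin{itemize}
\item[(D1)] A non-trivial perfect finite subgroup is simple and has even order.
\item[(D2)] In a solvable finite subgroup, the non-trivial unipotent elements have between them at most one fixed point on $\PP^1$ if $\ell\geq5$, and at most four if $\ell=3$.
\end{itemize}
For (D2), note that a solvable subgroup of order divisible by $\ell$ lies in a Borel subgroup, unless $\ell=3$ and it is $A_4$ or $S_4$. These two groups each have four subgroups of order $3$.

\begin{defn}
Let $K$ be a number field and $\rhobar:G_K\to\GL_2(\Flbar)$ a continuous representation.
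\begin{enumerate}
\item We call $\rhobar$ \emph{large} if $\rhobar(G_{\widetilde{K}})$ is not solvable.
\item We call $\rhobar$ \emph{decomposed generic} if some prime $q\neq\ell$ splits completely in $K$ and has the following property: for all $v\mid q$, the representation $\rhobar$ is unramified at $v$ and the ratio of the eigenvalues of $\rhobar(\Frob_v)$ is not $q^{\pm1}$.
\end{enumerate}
\end{defn}

The next lemma is a variant of \cite[Lemma 2.3]{AN}.

\begin{lem}\label{lem:generic}
If $\rhobar$ is large, then it is decomposed generic and $\rhobar(G_{K(\zeta_\ell)})$ is not solvable.
\end{lem}

\begin{proof}
Let $M/\Q$ be a finite Galois extension containing $\zeta_\ell$ and the extension of $K$ cut out by $\rhobar$. Let $H$ be the last term of the derived series of $\Gal(M/\widetilde{K})$. This group is perfect, is normal in $\Gal(M/\Q)$, and fixes $\zeta_\ell$. Its projective image $S$ under $\rhobar$ is non-trivial, hence is a non-abelian simple group of even order by (D1). This proves the second claim.

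Each $\sigma\in\Gal(M/\Q)$ gives a surjection $H\to S$, sending $h$ to the class of $\rhobar(\sigma h\sigma^{-1})$. Let $N_1,\dots,N_r$ be the distinct kernels of these maps. The quotients $H/N_i$ are non-abelian and simple, so $H\to\prod_iH/N_i$ is surjective by Goursat's lemma. Choose $h\in H$ of order $2$ in every $H/N_i$, and a prime $q\ne\ell$, unramified in $M$, whose Frobenius class contains $h$. Then $q$ splits completely in $K$ and $q\equiv1\pmod\ell$. For each $v\mid q$, the element $\rhobar(\Frob_v)$ has projective order $2$, so its eigenvalues have ratio $-1\neq q^{\pm1}$.
\end{proof}

\subsection{Automorphic inputs}\label{sec:inputs}
For the rest of this section, $K$ is an imaginary CM field. A representation $\rho:G_K\to\GL_2(\Qlbar)$ is \emph{ordinary} (of weight $0$) at $v\mid\ell$ if $G_{K_v}$ preserves a line, and an open subgroup of inertia acts trivially on this line and by $\epsilon_\ell^{-1}$ on the quotient.

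We quote four results. The first is a special case of the ordinary lifting theorem \cite[Theorem 8.1]{AKT}, proved in the appendix to that paper. It allows $\zeta_\ell\in K$.

\begin{thm}\label{thm:ALT}
Let $\ell\notin\{2,5\}$ be a prime and $\rho:G_K\to\GL_2(\Qlbar)$ a continuous representation. Assume the following.
\begin{enumerate}
\item $\rho$ is ramified at only finitely many places, is ordinary at all $v\mid\ell$, and has determinant $\epsilon_\ell^{-1}$.
\item $\rhobar$ is decomposed generic, and $\rhobar(G_{K(\zeta_\ell)})$ is not solvable (so it acts irreducibly).
\item $\rhobar\cong\overline{r_\ell(\pi)}$ for an $\iota_\ell$-ordinary cuspidal automorphic representation $\pi$ of $\PGL_2(\A_K)$ of weight $0$.
\end{enumerate}
Then $\rho\cong r_\ell(\Pi)$ for a cuspidal automorphic representation $\Pi$ of weight $0$.
\end{thm}

The second is a special case of \cite[Corollary 9.14]{AKT}.

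\begin{thm}\label{thm:seed}
Suppose that $\zeta_5\notin K$. Let $A/K$ be an elliptic curve with split multiplicative reduction at all $v\mid5$. If the representation of $G_K$ on $A[5]$ is decomposed generic and the image of $G_{K(\zeta_5)}$ is not solvable, then $A$ is modular.
\end{thm}

The third is solvable base change and descent \cite[Proposition 6.5.13]{ACC}.

\begin{thm}\label{thm:BC}
Let $L/K$ be a solvable Galois extension of imaginary CM fields, and let $\rho:G_K\to\GL_2(\Qlbar)$ be continuous with $\rho|_{G_L}$ irreducible. Then $\rho$ is of the form $r_\ell(\pi)$, with $\pi$ cuspidal of weight $0$, if and only if $\rho|_{G_L}$ is.
\end{thm}

The fourth is due to Varma \cite{Var}.

\begin{thm}\label{thm:Varma}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_2(\A_K)$, and let $v\nmid\ell$ be a finite place. Under $\iota_\ell$, the restriction of $r_\ell(\pi)$ to the Weil group at $v$ has the same semisimplification as the Langlands parameter of $\pi_v\otimes|\det|^{-1/2}$.
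\end{thm}

\subsection{Toric compatible systems}

\begin{defn}
A \emph{system} over a number field $L$ is a family $V=(V_\ell)_\ell$ of continuous two-dimensional $\Qlbar$-representations of $G_L$, with $\det V_\ell=\epsilon_\ell^{-1}$, which has the following property. For all but finitely many places $v$, the $V_\ell$ with $v\nmid\ell$ are unramified at $v$, and the number $a_v(V)=\iota_\ell\tr(\Frob_v\mid V_\ell)$ is independent of $\ell$.

The system is \emph{toric} at a finite place $v$ if, for every $\ell$, there is an exact sequence
\[
0\to\Qlbar\to V_\ell\to\Qlbar(-1)\to0
\]
of representations of some open subgroup of $G_{L_v}$.
\end{defn}

In this sequence we may take the open subgroup to be normal. The line $\Qlbar$ is its space of invariants, since $\epsilon_\ell$ has infinite order on it. So $G_{L_v}$ preserves this line and acts on it by a character of finite order. In particular, if $V$ is toric at $v\mid\ell$, then $V_\ell$ is ordinary at $v$.

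A system $V$ over $K$ is \emph{modular} if there is a cuspidal $\pi$ of weight $0$ with $r_\ell(\pi)\cong V_\ell^{\mathrm{ss}}$ for one prime $\ell$. The same then holds for all $\ell$, by the Chebotarev density theorem.

\begin{prop}\label{prop:transfer}
Let $V$ and $W$ be systems over $K$, and let $\ell\notin\{2,5\}$ be a prime. Assume the following.
\begin{enumerate}
\item $\Vbar_\ell$ and $\overline{W}_\ell$ are isomorphic and large.
\item At each $v\mid\ell$, the system $V$ is toric and $W_\ell$ is ordinary.
\end{enumerate}
If $V$ is modular, then so is $W$.
\end{prop}

\begin{proof}
Let $\pi$ correspond to $V$. Its central character is trivial because $\det V_\ell=\epsilon_\ell^{-1}$. By Theorem~\ref{thm:ALT} and Lemma~\ref{lem:generic}, it is enough to show that $\pi$ is $\iota_\ell$-ordinary. We argue as in \cite[Corollary 9.2]{AKT}.

Let $v\mid\ell$ and choose a prime $\ell'\neq\ell$. The semisimplification of $V_{\ell'}|_{G_{K_v}}$ is $\nu\oplus\nu^{-1}\epsilon_{\ell'}^{-1}$, with $\nu$ of finite order. By Theorem~\ref{thm:Varma}, $\pi_v$ is a subquotient of the normalized induction of $\nu|\cdot|^{1/2}\otimes\nu^{-1}|\cdot|^{-1/2}$. Now $\pi_v$ is unitary and generic, and the exponents of an irreducible unitary principal series have absolute value less than $1/2$. So the induction is reducible, $\nu^2=1$, and $\pi_v$ is the twist of the Steinberg representation by $\nu$. The associated $U_v$-eigenvalue is the value of $\nu$ at a uniformizer, which is a unit. As $\pi$ has weight $0$, it is $\iota_\ell$-ordinary at $v$ (cf.\ \cite[Lemma 5.6]{Ger}).
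\end{proof}

\section{Cyclic covers of elliptic curves}\label{sec:covers}

Throughout this section, $E:y^2=h(x)$ is an elliptic curve over a number field $K$, with origin $O$. We fix an odd integer $n\geq3$ and set $L=K(\zeta_n)$.

\subsection{The family and its cohomology}
We recall the construction of \cite[\S3]{OAI}. For $t$ with $h(t)\neq0$, consider the quadratic twist and the points
\[
E_t:\ h(t)y^2=h(x),\qquad Q_t=(t,1),\qquad P_t=nQ_t.
\]
If $t=x(Q)$ for a point $Q$ of $E$, then $(x,y)\mapsto(x,y(Q)y)$ identifies $(E_t,Q_t)$ with $(E,Q)$. So the five points $O,\pm Q_t,\pm P_t$ are distinct for all but finitely many $t$. For such $t$ there is a unique function $f_t$ on $E_t$ with
\[
\operatorname{div}(f_t)=(P_t)-(-P_t)-n(Q_t)+n(-Q_t),\qquad f_t(O)=1,
\]
because this divisor has degree $0$ and sum $O$. Uniqueness gives
\begin{equation}\label{eq:inverse}
f_t(-X)=f_t(X)^{-1}.
\end{equation}

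Let $C_t$ be the smooth projective curve $z^n=f_t(X)$. It is a $\mu_n$-cover of $E_t$, totally ramified over $\pm P_t$ and unramified elsewhere, so it has genus $n$. By \eqref{eq:inverse} it has an involution $w(X,z)=(-X,z^{-1})$, and conjugation by $w$ inverts $\mu_n$. We fix a dense open subset $U\subset\A^1_K$ over which the $C_t$ form a smooth proper family.

Let $t\in U(K)$ and let $\theta:\mu_n\to\C^\times$ be a character. We write $V_{\theta,\ell}$ for the $\iota_\ell^{-1}\theta$-eigenspace in $H^1(C_t,\Qlbar)$, which is a representation of $G_L$. The parameter $t$ is suppressed from this notation. Note that $V_{1,\ell}=H^1(E_t,\Qlbar)$.

\begin{prop}\label{prop:systems}\leavevmode
\begin{enumerate}
\item Each $V_\theta=(V_{\theta,\ell})_\ell$ is a system over $L$.
\item If $\theta/\theta'$ has prime order $\ell$, then $\Vbar_{\theta,\ell}\cong\Vbar_{\theta',\ell}$.
\item If $\theta$ has order $3$, there is an elliptic curve $A_t/K$ with $V_{\theta,\ell}\cong H^1(A_t,\Qlbar)|_{G_L}$ for all $\ell$.
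\end{enumerate}
\end{prop}

\begin{proof}
The first part is clear for $\theta=1$, so let $\theta\neq1$. The cover and $\theta$ define a rank one local system $\mathcal{L}_\theta$ on $E_t\setminus\{\pm P_t\}$, with non-trivial monodromy at both punctures. Its compactly supported cohomology vanishes in degrees $0$ and $2$, and equals $V_{\theta,\ell}$ in degree $1$. The Euler characteristic is $-2$, so $\dim V_{\theta,\ell}=2$.

The cup product pairs $V_{\theta,\ell}$ perfectly with $V_{\theta^{-1},\ell}$, and $w$ interchanges these spaces. Thus $(\alpha,\beta)\mapsto\alpha\cup w^*\beta$ is a perfect $G_L$-equivariant pairing on $V_{\theta,\ell}$ with values in $\Qlbar(-1)$. It is alternating, since $\beta\cup w^*\alpha=w^*\beta\cup\alpha=-\alpha\cup w^*\beta$. Hence $\det V_{\theta,\ell}=\epsilon_\ell^{-1}$.

Let $v\nmid n\ell$ be a place of $L$ at which the cover has good reduction, with residue field $k_v$. Then $V_{\theta,\ell}$ is unramified at $v$, and the trace formula gives
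\begin{equation}\label{eq:trace}
\iota_\ell\tr(\Frob_v\mid V_{\theta,\ell})=-\sum_{X\in E_t(k_v)\setminus\{\pm P_t\}}\theta(\sigma_X).
\end{equation}
Here $\sigma_X\in\mu_n$ describes the action of Frobenius on the fibre over $X$, and depends on neither $\theta$ nor $\ell$. This proves (1).

For $\theta=1$, the right hand side of \eqref{eq:trace} is $2-\#E_t(k_v)=a_v(V_1)+1-\#k_v$. We have $\#k_v\equiv1\pmod n$ because $\zeta_n\in L$. So \eqref{eq:trace} holds modulo $n$ for the trivial character as well. In (2), the prime $\ell$ divides $n$, and $\iota_\ell^{-1}\theta$ and $\iota_\ell^{-1}\theta'$ have the same reduction. The two residual representations therefore have the same traces at almost all Frobenius elements, and the same determinant. They are isomorphic by the Chebotarev and Brauer--Nesbitt theorems.

For (3), the curve $C'_t:z^3=f_t(X)$ has first cohomology $V_1\oplus V_\theta\oplus V_{\theta^{-1}}$. The involution $w$ acts by $-1$ on the first summand and interchanges the other two. So $A_t=C'_t/w$ has first cohomology isomorphic to $V_\theta$ over $L$. It is a curve of genus one over $K$, and the image of $(O,1)$ is a rational point.
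\end{proof}

\subsection{A computation of stable reduction}
The next proposition is what allows us to stay in the ordinary setting. There is no assumption on the reduction of $E$ at $v$, and $v$ may divide $n$.

\begin{prop}\label{prop:toric}
Let $v$ be a finite place of $K$, and let $Q_0\in E(K_v)$ have exact order $n$. If $t\in U(K)$ is sufficiently close to $x(Q_0)$ in $K_v$, then for every $\theta\neq1$ the system $V_\theta$ is toric at all places of $L$ above $v$.
\end{prop}

\begin{proof}
We work over $K_v$. The map $x$ is \'etale at $Q_0$, so every $t$ close to $x(Q_0)$ is $x(Q)$ for a point $Q\in E(K_v)$ close to $Q_0$. We use $Q$ as the parameter and write $C_Q$ for $C_t$. The $f_t$ then come from one rational function $f(X,Q)$ on $E\times E$. The horizontal part of its divisor is supported on the four sections $X=\pm Q$ and $X=\pm nQ$.

We first extend the family across $Q_0$; this step takes place in characteristic zero. Over $Q_0$, the sections $X=\pm nQ$ cross transversally at $X=O$, and there is no other collision among the four sections. Blow up the point $(O,Q_0)$. The fibre over $Q_0$ becomes $E\cup D$ with $D\cong\PP^1$. The two colliding sections now meet $D$ at distinct points, away from the node. The involution $X\mapsto-X$ lifts to the blow-up and preserves every component of every fibre. By \eqref{eq:inverse}, $f$ has order $0$ along each such component. In particular, $f$ is a unit at the node.

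Restrict to a small Zariski neighbourhood of $Q_0$ in the base, and normalize the blown-up surface in the extension $z^n=f$. Away from the sections $X=\pm nQ$, the function $f$ is locally a unit times an $n$th power, so the normalization is \'etale over the surface. Along those two sections we extract an $n$th root of a local equation, so the normalization is smooth over the base. We obtain a family of nodal curves extending the $C_Q$, whose fibre over $Q_0$ is
\[
C_0=E'\cup D'.
\]
Here $D'\to D$ is cyclic and totally ramified at exactly two points, so $D'$ has genus $0$. The \'etale cover $E'\to E$ is given by the $n$th root of a function with divisor $n(-Q_0)-n(Q_0)$. It is geometrically connected, because $2Q_0$ has exact order $n$. The two components meet in $n\geq3$ geometric points, so $C_0$ is stable.

Let $\overline{M}$ be the coarse moduli scheme of stable curves of genus $n$, which is projective over $\Z$ \cite{Knu}. The map $Q\mapsto[C_Q]\in\overline{M}(K_v)$ extends continuously to $Q_0$, with value $[C_0]$. The reduction map
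\[
\overline{M}(K_v)=\overline{M}(\mathcal{O}_{K_v})\to\overline{M}(k_v)
\]
is locally constant, and it takes the class of a curve to the class of its stable reduction. So for $Q$ close to $Q_0$, the curves $C_Q$ and $C_0$ have isomorphic stable reductions over $\overline{k}_v$.

From now on we replace $K_v$ by finite extensions as needed. Let $\tau\in\{0,1\}$ be the toric rank of the semistable reduction of $E$. The stable reduction of $C_0$ is obtained by gluing those of the $n$-pointed curves $E'$ and $D'$ along their marked points. The dual graph of the first has first Betti number $\tau$, since $E'$ is isogenous to $E$. The dual graph of the second is a tree. Joining them by $n$ edges gives a graph with first Betti number $\tau+n-1$. This is the toric rank of the reduction of $\Jac(C_Q)$ \cite[\S9.2, Example 8]{BLR}.

Now $\Jac(C_Q)$ is isogenous to $E\times B$, where $B$ has dimension $n-1$ and $H^1(B,\Qlbar)=\bigoplus_{\theta\neq1}V_{\theta,\ell}$. The reduction of $B$ has toric rank $n-1$, so it is purely toric. Hence $B$ is the rigid analytic quotient of $\mathbb{G}_m^{n-1}$ by a lattice \cite{BL}. For every $\ell$, including the residue characteristic, this gives an exact sequence
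\[
0\to\Qlbar^{\,n-1}\to H^1(B,\Qlbar)\to\Qlbar(-1)^{n-1}\to0
\]
of representations of an open subgroup of $G_{K_v}$. If $V_{\theta,\ell}$ meets the left hand term in dimension $d$, its determinant is $\epsilon_\ell^{d-2}$ on that subgroup. So $d=1$, and $V_\theta$ is toric.
\end{proof}

\subsection{A computation of monodromy}
The remaining ingredient is largeness of the residual representations. A closely related computation, by a different method, is in \cite[\S4]{OAI}.

\begin{prop}\label{prop:large}
Let $\theta$ have prime order $m$, and let $\ell\neq m$ be an odd prime. Then $\Vbar_{\theta,\ell}$ is large for all $t\in U(K)$ outside a thin set.
\end{prop}

\begin{proof}
Let $C'_t$ be the curve $z^m=f_t(X)$, and let $\mathcal{V}$ be the $\theta$-eigenspace in $H^1(C'_t,\Flbar)$. Since $\ell\neq m$, the semisimplification of $\mathcal{V}$ is $\Vbar_{\theta,\ell}$. As $t$ varies, these spaces form a local system on $U_L$ with finite monodromy. By Hilbert irreducibility \cite[Propositions 3.2.1 and 3.3.1]{Ser}, the image of $G_{\widetilde{L}}$ on $\mathcal{V}$ contains the geometric monodromy group for all $t\in U(K)$ outside a thin set. It suffices to show that the projective image $\Gamma$ of this group is not solvable. We will find $m$ non-trivial unipotent elements of $\Gamma$ with distinct fixed lines. This is enough by (D2), because $m\geq3$, and $m\geq5$ if $\ell=3$.

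We work over $\C$, pull back the family along $Q\mapsto x(Q)$, and fix a base point $Q$. Put $P=nQ$ and $\Sigma=E(\C)\setminus\{\pm P\}$. Then $\mathcal{V}=H^1(\pi_1(\Sigma),\Flbar(\chi))$ for a character $\chi$ of order $m$ whose kernel defines the cover $C'$. The $\theta^{-1}$-eigenspace $\mathcal{V}'$ has the same description with $\chi^{-1}$ in place of $\chi$.

\emph{Step 1: Dehn twists.} Let $d\subset\Sigma$ be a simple closed curve bounding a disc that contains $\pm P$. Translate by $P$, so that the branch points are $O$ and $2nQ$, and let the second travel once around the first inside the disc. This loop is contractible in $E(\C)$, so it lifts under $Q\mapsto2nQ$ to a closed loop of parameters. We may perturb it to avoid the finitely many excluded values of $Q$. Its monodromy on $\Sigma$ is the Dehn twist about $d$.

We have $\chi(d)=1$, so $d$ has $m$ disjoint closed lifts $\delta_i$ to $C'$. Up to a deck transformation, the monodromy on $C'$ is the product of the Dehn twists about the $\delta_i$. Therefore $\Gamma$ contains the class of the operator
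\[
T_d:\phi\mapsto\phi\pm\sum_i\phi(\delta_i)\delta_i^*,
\]
where $\delta_i^*$ is the Poincar\'e dual of $\delta_i$. It is unipotent because the $\delta_i$ are disjoint.

Let $\zeta$ be the value of $\chi$ on a small loop around $P$; it has order $m$. Regard $d$ as an element of $\pi_1(\Sigma)$. We can number the lifts so that $\phi(\delta_i)=\zeta^i\phi(d)$ for $\phi\in\mathcal{V}$ and $\phi'(\delta_i)=\zeta^{-i}\phi'(d)$ for $\phi'\in\mathcal{V}'$. Then $(T_d-1)\phi=\phi(d)e$, where $e=\pm\sum_i\zeta^i\delta_i^*$ satisfies $e\cup\phi'=\pm m\phi'(d)$. So if evaluation at $d$ is non-zero on both $\mathcal{V}$ and $\mathcal{V}'$, then $T_d$ is non-trivial on $\mathcal{V}$, with fixed line $\{\phi:\phi(d)=0\}$.

\emph{Step 2: a choice of curves.} Cut $\Sigma$ along a simple closed curve that does not separate $E(\C)$. The result is a disc with three holes: the two punctures and one side of the cut. Standard loops $g_+$, $a$, $g_-$ around $P$, the cut and $-P$ give a presentation
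\[
\pi_1(\Sigma)=\langle g_+,a,g_-,b\mid g_+ag_-=bab^{-1}\rangle,\qquad\chi(g_\pm)=\zeta^{\pm1}.
\]
Dragging $P$ around a loop that crosses the cut once is a homeomorphism of $\Sigma$. It fixes the homology classes of $g_\pm$ and changes that of $a$ by $\pm[g_+]$. After applying a power of it to our choices, we may assume that $\chi(a)=\zeta^2$.

The loop $c=ag_-$ is represented by a simple closed curve around the second and third holes, and $\chi(c)=\zeta$. The Dehn twist about $c$ fixes $g_+$ and conjugates $g_-$ by $c$. The loop $g_+g_-$ is represented by a simple closed curve around the two punctures. Hence each
\[
d_j=g_+c^jg_-c^{-j}\qquad(0\leq j<m)
\]
is represented by a curve of the kind considered in Step 1.

\emph{Step 3: cocycles.} Since $\chi(g_+)\neq1$, each class in $\mathcal{V}$ contains a unique cocycle $\phi$ with $\phi(g_+)=0$. The cocycle relation gives
\[
\phi(rsr^{-1})=\chi(r)\phi(s)+(1-\chi(s))\phi(r).
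\]
As $\chi(a)\neq1$, the relation in $\pi_1(\Sigma)$ determines $\phi(b)$ and puts no condition on $\phi(a)$ and $\phi(g_-)$. So $\phi(g_-)$ and $\phi(c)$ are coordinates on $\mathcal{V}$. Using $(\zeta-1)\phi(c^j)=(\zeta^j-1)\phi(c)$, we compute
\begin{align*}
\phi(d_j)&=\zeta\bigl(\zeta^j\phi(g_-)+(1-\zeta^{-1})\phi(c^j)\bigr)\\
&=\zeta^j\bigl(\zeta\phi(g_-)+(1-\zeta^{-j})\phi(c)\bigr).
\end{align*}
These $m$ linear forms are non-zero and pairwise non-proportional. The same formula holds on $\mathcal{V}'$ with $\zeta^{-1}$ in place of $\zeta$. By Step 1, the $T_{d_j}$ are $m$ non-trivial unipotent elements with distinct fixed lines.
\end{proof}

\section{Modularity of elliptic curves over CM fields}\label{sec:modularity}

We now choose the prime $p$, the base field and the parameter $t$ so that Proposition~\ref{prop:transfer} applies to each congruence in \eqref{eq:chain}.

\begin{theorem}\label{thm:CM}
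Let $E$ be an elliptic curve over an imaginary CM field $F$ with $\zeta_5\notin F$. Then $E$ is modular.
\end{theorem}

\begin{proof}
We may assume that $E$ does not have CM.

\emph{The prime.} By Serre's open image theorem \cite{Ser72}, $G_{\widetilde{F}}$ acts on $E[p]$ with image $\GL_2(\F_p)$ for all sufficiently large $p$. Choose such a prime $p>5$ which splits completely in $F(E[3])$ and above which $E$ has good reduction. At each $v\mid p$, the trace of Frobenius $a_v$ of $E$ satisfies $a_v\equiv2\pmod3$ and $|a_v|\leq2\sqrt{p}<p$. So $p\nmid a_v$, and $E$ has good ordinary reduction at $v$. Set $n=3p$.

\emph{The base field.} There exist solvable Galois extensions of $\Q$ with prescribed Galois completions at finitely many places, linearly disjoint from any given number field \cite[Lemma 4.1.2]{CHT}. Choose such an extension $M$ which is totally real and linearly disjoint from $\widetilde{F}(\zeta_5)$, and whose completions above $3$, $5$ and $p$ are those of the Galois closure of $F(E[n])$. Set $K=FM$ and $L=K(\zeta_n)$. These are imaginary CM fields, Galois and solvable over $F$. They have the following properties.
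\begin{itemize}
\item $\zeta_5\notin K$.
\item $E[n]\subset E(K_v)$ for every place $v\mid15p$ of $K$.
\item $\widetilde{L}=\widetilde{F}M(\zeta_n)$ is solvable over $\widetilde{F}$, so the representation of $G_L$ on $E[p]$ is large.
\end{itemize}

\emph{The parameter.} Apply the construction of \S\ref{sec:covers} to $E/K$, and let $\eta$ and $\psi$ be characters of $\mu_n$ of orders $3$ and $p$. The complement of a thin subset of $K$ is dense in $\prod_{v\mid15p}K_v$, by weak approximation and \cite[Theorem 3.5.3]{Ser}. By Propositions~\ref{prop:toric} and~\ref{prop:large}, we can therefore choose $t\in U(K)$ such that:
\begin{itemize}
\item[(a)] $V_\eta$, $V_{\eta\psi}$ and $V_\psi$ are toric at every place of $L$ dividing $15p$;
\item[(b)] $\Vbar_{\eta,5}$, $\Vbar_{\eta,p}$ and $\Vbar_{\psi,3}$ are large.
\end{itemize}
Since $E_t$ is a quadratic twist of $E$, we also have:
\begin{itemize}
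\item[(c)] $V_{1,p}$ is ordinary at every place above $p$, and $\Vbar_{1,p}$ is large.
\end{itemize}

\emph{The first term.} Let $A_t/K$ be the elliptic curve attached to $\eta$ by Proposition~\ref{prop:systems}. Let $v\mid5$. By (a), some power of Frobenius at $v$ has eigenvalue $1$ on $H^1(A_t,\overline{\Q}_3)$, which rules out potentially good reduction. So $A_t$ has potentially multiplicative reduction at every $v\mid5$. By weak approximation, a single quadratic twist of $A_t$ has split multiplicative reduction at all these places. Its mod $5$ representation is large by (b). This twist is modular by Lemma~\ref{lem:generic} and Theorem~\ref{thm:seed}, and hence so is $A_t$. As $A_t$ does not have CM, Theorem~\ref{thm:BC} shows that the system $V_\eta$ is modular over $L$.

\emph{The three congruences.} We apply Proposition~\ref{prop:transfer} over $L$, taking $(V,W,\ell)$ to be successively
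\[
(V_\eta,V_{\eta\psi},p),\qquad(V_{\eta\psi},V_\psi,3),\qquad(V_\psi,V_1,p).
\]
In each case the two residual representations are isomorphic by Proposition~\ref{prop:systems}(2). They are large by (b) in the first two cases and by (c) in the third. The conditions at places above $\ell$ follow from (a) and (c).

We conclude that $V_1$ is modular, so $E_t$ is modular over $L$. Undoing the quadratic twist, $E$ is modular over $L$. Finally, $H^1(E,\overline{\Q}_p)$ is irreducible on $G_L$, so $E$ is modular over $F$ by Theorem~\ref{thm:BC}.
\end{proof}

\begin{corollary}\label{cor:IQ}
All elliptic curves over an imaginary quadratic field $F$ are modular. In particular, this holds when $X_0(15)(F)$ is finite.
\end{corollary}

\begin{proof}
A quadratic field does not contain $\zeta_5$, so Theorem~\ref{thm:CM} applies.
\end{proof}

\end{document}
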